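# Regularity of periods on quasi-split symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a symmetric space of a reductive $p$-adic group $G$. By a theorem of Prasad, $X$ carries a generic representation only if it is quasi-split. We prove analogues for quasi-split $X$ of the regularity and density theorems of Harish-Chandra. The relative Bessel distribution of every distinguished generic representation is a locally integrable function, and the Whittaker module of $X$ is detected by the free orbits of a maximal unipotent subgroup. In the group case this gives the local integrability of Bessel distributions for all quasi-split groups. When the restricted root system is reduced, we also prove that all relative characters are locally integrable and that regular orbital integrals are dense among invariant distributions.

## 1. Introduction

Let $k$ be a finite extension of $\mathbb Q_p$, with uniformizer $\varpi$ and residue field of order $q$. Let $G$ be a connected reductive $k$-group with an involution $\theta$, and let $K$ be the identity component of $G^\theta$. We use the same letter for a group and its $k$-points. Put $X=G(k)/K(k)$, and let $\mathcal S(X)$ be the space of locally constant, compactly supported functions on $X$. The pair $(G,\theta)$ is *quasi-split* if some Borel subgroup over $\bar k$ is opposite to its image under $\theta$.

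Harmonic analysis on $G$ rests on two theorems of Harish-Chandra [HC]: characters are locally integrable functions, and regular orbital integrals determine all invariant distributions. On $X$, two kinds of distributions take the place of characters. Both occur as local terms in relative trace formulas.

For the first kind, suppose that $G$ is quasi-split over $k$. Let $B=TU$ be a Borel subgroup and $\psi$ a non-degenerate character of $U$. Let $\pi$ be irreducible and admissible. A $G$-map $\alpha:\mathcal S(X)\to\pi$ is the same thing as a $K$-invariant form on $\pi^\vee$. Composing $\alpha$ with a $\psi$-Whittaker functional $\ell$ gives the *relative Bessel distribution* $\ell\circ\alpha$ on $X$. It is a linear form on the twisted Jacquet module $\mathcal S(X)_{U,\psi}$.

Prasad [Pr] proved that this module vanishes unless $(G,\theta)$ is quasi-split. He showed that any $U$-orbit carrying a Whittaker functional, however small, forces the existence of a free $U$-orbit. Sakellaridis explained this by the moment map in the appendix to [Pr].

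In the quasi-split case, let $X^\circ$ be the set of $gK$ for which $g^{-1}Bg$ is opposite to its image under $\theta$. This is an open set of full measure on which $U$ acts freely and properly. For $f\in\mathcal S(X)$ put
$$O_f(x)=\int_U f(u^{-1}x)\,\psi(u)^{-1}\,du,\qquad x\in X^\circ .$$

**Question.** Do the free orbits see all of $\mathcal S(X)_{U,\psi}$? Is a relative Bessel distribution a function, with no part supported on the small orbits?

Our main theorem answers both parts. In view of [Pr], it covers every distinguished generic representation of every $p$-adic symmetric space.

**Theorem 1.** *Assume that $G$ is quasi-split over $k$ and that $(G,\theta)$ is quasi-split.*

1. *The map $f\mapsto O_f$ is injective on $\mathcal S(X)_{U,\psi}$. Each $O_f$ is locally integrable on $X$, and $|O_f|$ is square-integrable on $U\backslash X^\circ$.*
2. *Every relative Bessel distribution is given by a locally integrable function on $X$, locally constant on $X^\circ$. On any given compact set, this function equals $\overline{O_\phi}$ for some $\phi\in\mathcal S(X)$.*

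Applying this to $G\times G$ with the exchange involution gives the following.

**Corollary 1.** *For every quasi-split $k$-group, the Bessel distribution of every irreducible generic representation is a locally integrable function. The Kloosterman integrals on the open Bruhat cell are weakly dense among the distributions that are equivariant for $\psi$ on both sides.*

The second kind of distribution exists for any $G$. If $\ell_1,\ell_2$ are $K$-invariant forms on $\pi$ and $\pi^\vee$, the *relative character* is $\Theta(f)=\ell_1(\pi(f)\ell_2)$, for $f\in\mathcal S(G)$. Rader and Rallis [RR] showed that both of Harish-Chandra's theorems can fail here. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$ for the eigenspaces of $\theta$.

**Theorem 2.** *Assume that $(G,\theta)$ is quasi-split and that its restricted root system over $\bar k$ is reduced.*

1. *Every relative character is a locally integrable function on $G$. The Fourier transform of every $K$-invariant distribution on $\mathfrak p$, on whose support the invariant polynomials are bounded, is locally integrable.*
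2. *If a test function on $X$ or on $\mathfrak p$ has integral zero over all regular semisimple $K$-orbits, then every $K$-invariant distribution kills it.*

These are the "nice" pairs of Sekiguchi [Se]. Among quasi-split pairs, the hypothesis excludes only those with a factor $(\mathfrak{sl}_{2n+1},\mathfrak s(\mathfrak{gl}_n\oplus\mathfrak{gl}_{n+1}))$.

**Remark 1.** Baruch proved that Bessel distributions are functions on the open cell, and proved local integrability in low rank [Ba1, Ba2]. Lapid and Mao [LM1] showed, for split groups, that this function is locally an orbital integral. For $\mathrm{GL}_n$, Chai [Ch] reduced the regularity problem to the local integrability of orbital integrals, and Miao [Mi] proved the latter over $\mathbb Q_p$ by estimating Kloosterman sums. The density statement for $\mathrm{GL}_n$ is due to Jacquet [Ja]. To our knowledge Corollary 1 was open for general groups.

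**Remark 2.** Local integrability of relative characters was known for Galois pairs [Ha], and for the pairs of Guo and Jacquet [Gu, Xu]; see also [Zh]. The archimedean counterpart of Theorem 2 goes back to [Se] and [LS].

We now describe the arguments. Section 2 records how quasi-splitness enters, through an inequality of Benoist and Kobayashi. Section 3 shows that the functions on $X$ which transform by one of Rodier's characters have proper support over the space of $U$-invariants. This reduces relative Bessel distributions to the integrals $O_\phi$. The geometric lemma needed for this is proved in Section 5.

Section 4 estimates $O_\phi$ in mean square near $X\smallsetminus X^\circ$, without bounding any individual exponential sum. The point is that averaging over a small torus removes the oscillation, and leaves an absolutely convergent integral over essentially $[U,U]$. That device is used for Whittaker–Plancherel theory in [SV, §6.3] and [BP1], and mean-square identities of the kind below appear for $\mathrm{GL}_n$ in [BP2]. Section 6 proves Theorem 2 by a homogeneity argument.

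## 2. Generalities on groups with involution

Fix a non-degenerate form $\langle\ ,\ \rangle$ on $\mathfrak g$, invariant under $G$ and $\theta$. Fix a non-trivial character $\psi_0$ of $k$ that is trivial on the ring of integers $\mathcal O$. The dual of a lattice $L$ for $\psi_0\langle\ ,\ \rangle$ is written $L^\perp$.

The map $\tau:X\to G$, $\tau(gK)=g\theta(g)^{-1}$, is proper and satisfies $\tau(gx)=g\tau(x)\theta(g)^{-1}$. If $\mathfrak k_x$ is the Lie algebra of the stabilizer of $x$, then
$$\mathfrak k_x^\perp=\{\xi\in\mathfrak g:\ \mathrm{Ad}(\tau(x))\,\theta\xi=-\xi\}.\tag{2.1}$$

Let $\mathcal N$ be the nilpotent cone in $\mathfrak p$. It is a finite union of $K$-orbits. Each $e\in\mathcal N$ lies in an $\mathfrak{sl}_2$-triple whose semisimple element $h$ is the derivative of a cocharacter $\gamma_e$ of $K$.

Let $s$ be a semisimple element of $\mathfrak p$ or of $\tau(X)$. Its connected centralizer $G_s$ is $\theta$-stable, and we write $K_s,\mathfrak p_s,\mathcal N_s$ for the objects attached to $(G_s,\theta)$. Over $\bar k$, the element $s$ lies in a maximal $\theta$-split torus or in its Lie algebra. So the restricted roots of $G_s$ form a subsystem of those of $G$, and the hypothesis of Theorem 2 passes to $G_s$ and to its derived group.

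For a cocharacter $\gamma$ of $K$ and a representation $V$ of $K$, let $\rho_V(\gamma)$ be the sum of the positive weights of $\gamma$ on $V$. Benoist and Kobayashi [BK] proved that a subalgebra $\mathfrak k$ of a complex semisimple Lie algebra $\mathfrak g$ satisfies $\rho_{\mathfrak k}\le\rho_{\mathfrak g/\mathfrak k}$ if and only if $\mathfrak k^\perp$ contains a regular element. For a quasi-split pair, $\mathfrak p$ contains regular semisimple elements of $\mathfrak g$. Hence
$$\rho_{\mathfrak k}(\gamma)\le\rho_{\mathfrak p}(\gamma)\quad\text{for all }\gamma.\tag{2.2}$$

Let $\Xi$ be Harish-Chandra's function on $G$, attached to a special maximal compact subgroup $G_0$. Let $\sigma\ge1$ be the usual logarithmic norm.

**Lemma 1.** *If $(G,\theta)$ is quasi-split, there is $r$ such that, for each compact $\Omega\subset X$,*
$$\mathrm{vol}(\Omega\cap g\Omega)\ll\sigma(g)^r\,\Xi(g).$$

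*Proof.* Covering $\Omega$ by translates, we may take $\Omega=G_0K/K$. The left side is then bi-invariant under $G_0$. Integrating it over $G_0gG_0$ shows that it is a constant multiple of
$$\mathrm{vol}_K(K\cap G_0gG_0)\big/\mathrm{vol}(G_0gG_0).$$

Write the Cartan decomposition of $K$ as $\bigcup_\gamma\omega\,\gamma(\varpi)\,\omega$, with $\omega$ compact and $\gamma$ running over the cocharacters of a maximal split torus. At most $O(\sigma(g)^r)$ of these sets meet $G_0gG_0$. For each such $\gamma$, the set has volume $\ll q^{\rho_{\mathfrak k}(\gamma)}$, while $\mathrm{vol}(G_0gG_0)\asymp q^{\rho_{\mathfrak g}(\gamma)}$.

By (2.2) we have $\rho_{\mathfrak k}\le\rho_{\mathfrak g}/2$. So the quotient is $\ll\sigma(g)^r\,\mathrm{vol}(G_0gG_0)^{-1/2}$. Finally, $\mathrm{vol}(G_0gG_0)^{-1/2}\ll\Xi(g)$ by [Wa, II.1.1]. ∎

For $e\in\mathcal N$, let $t(e)$ be the trace of $\mathrm{ad}\,h$ on the centralizer $\mathfrak k_e$.

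**Lemma 2.** *Under the hypothesis of Theorem 2, if $\mathfrak g\ne0$ is semisimple, then $t(e)<\dim\mathfrak p$ for every $e\in\mathcal N$.*

*Proof.* Grade $\mathfrak g$ by $h$. The map $\mathrm{ad}\,e:\mathfrak k_j\to\mathfrak p_{j+2}$ is onto for $j\ge-1$ and injective for $j\le -1$. So $t(e)=\sum_{j>0}j(\dim\mathfrak k_j-\dim\mathfrak p_{j+2})$, which rearranges to
$$\dim\mathfrak p-t(e)=\dim\mathfrak p_0+\dim\mathfrak p_1+\rho_{\mathfrak p}(\gamma_e)-\rho_{\mathfrak k}(\gamma_e).$$
If $\mathfrak p_0\neq0$, we conclude by (2.2). If $\mathfrak p_0=0$, the centralizer of $e$ in $\mathfrak p$ consists of nilpotent elements, that is, $e$ is distinguished. For distinguished nilpotent elements of nice pairs the inequality is Sekiguchi's theorem [Se, §6]; see also [LS] and [Ai]. ∎

## 3. Whittaker model

In Sections 3 to 5 we assume the hypotheses of Theorem 1. Let $\bar B\supset T$ be opposite to $B$, and grade $\mathfrak g=\bigoplus\mathfrak g_j$ by the height of roots. There is a regular nilpotent $\nu\in\mathfrak g_{-1}$ with $\psi(\exp Y)=\psi_0\langle\nu,Y\rangle$ for $Y\in\mathrm{Lie}(U)$.

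Let $\Lambda$ be the following finite set of dominant characters of $T$: the characters $2\rho_P$, for the proper parabolic $k$-subgroups $P\supset B$, together with a basis of the $k$-rational characters of $G$ and the inverses of these. Let $V_\lambda$ be the irreducible representation with highest weight $\lambda$.

Given a second Borel $k$-subgroup $B'$, with unipotent radical $U'$, put
$$\Delta_\lambda(g)=v^*(gv').$$
Here $v^*\ne0$ is a $U$-invariant linear form on $V_\lambda$, and $v'\neq0$ is a $U'$-fixed vector. The function $\Delta_\lambda$ is invariant under $U\times U'$ and is an eigenfunction of $B\times B'$. Put $\Delta=\Delta_{2\rho_B}$. It is non-zero exactly on the open $(B,B')$-double coset.

The following lemma is proved in Section 5.

**Lemma 3.** *Let $\nu'$ be a regular nilpotent element whose Borel subgroup is opposite to $B'$. There are compact neighbourhoods $\mathcal C$ of $\nu$ and $\mathcal C'$ of $\nu'$ such that, for every $c>0$, the set*
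$$\{g\in G:\ \mathrm{Ad}(g)\mathcal C'\cap\mathcal C\ne\varnothing,\ \ |\Delta_\lambda(g)|\le c\text{ for all }\lambda\in\Lambda\}$$
*is relatively compact.*

On $X$ we take $B'=\theta(B)$, and write $\Delta_\lambda(x)$ for $\Delta_\lambda(\tau(x))$. These functions are $U$-invariant, and $X^\circ=\{\Delta\ne0\}$. The sets
$$X_c=\{x:\ |\Delta_\lambda(x)|\le c\text{ for all }\lambda\in\Lambda\}$$
are open, closed and $U$-stable, and they exhaust $X$.

We recall the subgroups of Rodier [Ro]. Choose a graded lattice $L\subset\mathfrak g$ with $\frac12[L,L]\subset L$ and $\langle\nu,L\rangle\subset\mathcal O$. Let $\delta=2\check\rho(\varpi)$, which acts on $\mathfrak g_j$ by $\varpi^{2j}$. For large $n$ put
$$\mathfrak j_n=\mathrm{Ad}(\delta^{-n})\varpi^nL,\qquad J_n=\exp\mathfrak j_n,\qquad \psi_n(\exp Y)=\psi_0\langle\nu,Y\rangle .$$
Then $\psi_n$ is a character of the group $J_n=U_n\cdot(J_n\cap\bar B)$, where $U_n=J_n\cap U$. It equals $\psi$ on $U_n$ and is trivial on $J_n\cap\bar B$. The $U_n$ increase to $U$, and the groups $J_n\cap\bar B$ shrink to $1$.

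Let $e_n$ be the projector onto the $(U_n,\psi)$-eigenspace of a smooth representation. For any vector $v$ and all large $n$, the vector $e_nv$ is a $(J_n,\psi_n)$-eigenvector, and it has the same image as $v$ in the twisted Jacquet module. We also have
$$\nu+\mathfrak j_n^\perp=\varpi^{-2n}\,\mathrm{Ad}(\delta^{-n})\,(\nu+\varpi^nL^\perp).\tag{3.1}$$

**Proposition 1.** *The following hold for all large $n$.*

1. *There is a compact subset of $U$ outside which $\langle uv,w\rangle=0$, for every smooth representation $V$ and all $v\in V$, $w\in V^\vee$ transforming under $J_n$ by $\psi_n$ and $\psi_n^{-1}$.*
2. *If a function $\Phi$ on $X$ transforms under $J_n$ by $\psi_n$, then its support meets each $X_c$ in a compact set.*

*Proof.* (1) If $\langle uv,w\rangle\ne0$, then $\psi_n$ and its conjugate by $u$ agree on $J_n\cap uJ_nu^{-1}$. By duality, $\nu+\mathfrak j_n^\perp$ meets $\mathrm{Ad}(u)(\nu+\mathfrak j_n^\perp)$. By (3.1), the element $\delta^nu\delta^{-n}$ then satisfies the first condition in Lemma 3, with $(B',\nu')=(B,\nu)$. For this choice each $\Delta_\lambda$ is constant on $U$, so Lemma 3 applies.

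(2) If $\Phi(x)\neq0$, then $\psi_n$ is trivial on $\exp(\mathfrak j_n\cap\mathfrak k_x)$. So $\nu+\mathfrak j_n^\perp$ meets $\mathfrak k_x^\perp$. Put $y=\delta^nx$. By (3.1) and (2.1), some $\xi\in\nu+\varpi^nL^\perp$ satisfies
$$\mathrm{Ad}(\tau(y))(-\theta\xi)=\xi .$$
Apply Lemma 3 with $(B',\nu')=(\theta B,-\theta\nu)$. Since $\Delta_\lambda(y)$ is a fixed multiple of $\Delta_\lambda(x)$ and $\tau$ is proper, the claim follows. ∎

For any $v\in V$ and $w\in V^\vee$, part (1) shows that
$$[v,w]=\int_{U_N}\langle uv,w\rangle\,\psi(u)^{-1}du$$
is independent of $N$ for large $N$. How large depends only on an open subgroup fixing $v$ and $w$. This is the stable integral of Lapid and Mao. It depends only on the images of $v$ and $w$ in $V_{U,\psi}$ and $V^\vee_{U,\psi^{-1}}$. We use the following result from [LM2, §2]:

$(\ast)$ *If $V$ is irreducible, the pairing between $V_{U,\psi}$ and $V^\vee_{U,\psi^{-1}}$ is non-degenerate.*

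For $f,\phi\in\mathcal S(X)$ put $Q(f,\phi)=[f,\bar\phi]$, where $\bar\phi$ is paired with $\mathcal S(X)$ by integration. For large $N$,
$$Q(f,f)=\mathrm{vol}(U_N)\,\|e_Nf\|^2_{L^2(X)}.\tag{3.2}$$

## 4. The main theorem

We need two known estimates. For some $r'$, and for every $A$,
$$\int_U\Xi(u)\sigma(u)^{-r'}du<\infty,\qquad \int_{[U,U]}\Xi(u)\sigma(u)^A\,du<\infty.\tag{4.1}$$
The first is Harish-Chandra's [Wa, II.4.5]. The second is in [BP1, Appendix B]; compare [SV, §6.3]. It remains true with $[U,U]$ replaced by the inverse image of a compact subset of $U/[U,U]$.

Let $S_m=\{x:|\Delta(x)|=q^{-m}\}$. These sets are open, closed, and stable under $U$ and under compact subgroups of $T$. Fix a compact $\Omega\subset X$. It misses $S_m$ for $m$ very negative. For $m\ge1$ we have:

* **(a)** $\mathrm{vol}(\Omega\cap S_m)\ll q^{-\epsilon m}$ for some $\epsilon>0$.
* **(b)** If $x$ and $ux$ both lie in $\Omega\cap S_m$, then $\sigma(u)\ll m$.

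Statement (a) holds because $\Delta$ is a non-zero regular function on the smooth irreducible variety $G/K$, so a small negative power of $|\Delta|$ is locally integrable. For (b), let $\mathbf u(g)$ be the $U$-coordinate of an element $g$ of the open $(B,\theta B)$-double coset. Its entries are regular functions on $G$ divided by a power of $\Delta$, and $u=\mathbf u(\tau(ux))\,\mathbf u(\tau(x))^{-1}$.

**Proposition 2.** *Let $f,\phi\in\mathcal S(X)$. For every $A$ we have, as $m\to\infty$,*
$$\int_{U\backslash S_m}|O_\phi|^2\ll m^{-A}.\tag{4.2}$$
*Moreover*
$$Q(f,\phi)=\int_Xf\,\overline{O_\phi}=\int_{U\backslash X^\circ}O_f\,\overline{O_\phi},\tag{4.3}$$
*and both integrals converge absolutely.*

*Proof.* Let $\Omega$ contain the supports of $f$ and $\phi$. Put $f_m=f1_{S_m}$ and $\phi_m=\phi1_{S_m}$. If $f$ is replaced by $f_m$, all the integrals in (4.3) are over compact sets, because $U$ acts properly on $X^\circ$. In that case (4.3) is Fubini's theorem.

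*Step 1: removing the oscillation.* Choose a compact open subgroup $T_1\subset T$ that fixes $f$, $\phi$ and $L$. It normalizes every $U_N$, and it fixes every $f_m$ and $\phi_m$. Put
$$\eta(u)=\frac1{\mathrm{vol}(T_1)}\int_{T_1}\psi(tut^{-1})^{-1}dt .$$
The orbit map $t\mapsto\mathrm{Ad}(t^{-1})\nu$ is a submersion from $T$ to $\mathfrak g_{-1}$. So $\eta$ is the Fourier transform of a smooth compactly supported measure on $\mathfrak g_{-1}$, viewed as a function on $U/[U,U]\simeq\mathfrak g_1$. Hence $\eta$ is supported in the inverse image $U^\flat$ of a compact subset of $U/[U,U]$.

The function $u\mapsto\int_Xf(u^{-1}x)\overline{\phi(x)}\,dx$ is invariant under conjugation by $T_1$. We may therefore replace $\psi^{-1}$ by $\eta$ in the integral over $U_N$. Letting $N\to\infty$ gives
$$Q(f,\phi)=\int_{U^\flat}\eta(u)\int_Xf(u^{-1}x)\,\overline{\phi(x)}\,dx\,du .\tag{4.4}$$
By Lemma 1 and (4.1), this double integral converges absolutely. The same formula holds, with the same $\eta$, for all the truncations $f_m$ and $\phi_m$. By dominated convergence,
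$$Q(f,\phi)=\sum_mQ(f_m,\phi)=\sum_m\int_{S_m}f\,\overline{O_\phi}.\tag{4.5}$$

*Step 2: the mean square of $O_\phi$.* The left side of (4.2) is $Q(\phi_m,\phi_m)$. In (4.4) for this pair, the inner integral is $\ll q^{-\epsilon m}$ by (a), and is $\ll\sigma(u)^r\Xi(u)$ by Lemma 1. Thus
$$\int_{U\backslash S_m}|O_\phi|^2\ll\int_{U^\flat}\min\big(q^{-\epsilon m},\,\sigma(u)^r\Xi(u)\big)\,du .$$
The volume of $\{\sigma(u)\le R\}$ grows at most exponentially in $R$. So for small $\epsilon'>0$, the region $\sigma(u)\le\epsilon'm$ contributes an exponentially small amount. By (4.1), the rest contributes $O(m^{-A})$ for every $A$. This proves (4.2).

*Step 3: the mean square without oscillation.* Put $I_f(x)=\int_U|f(u^{-1}x)|\,du$. By (b), Lemma 1 and the first estimate in (4.1),
$$\int_{U\backslash S_m}I_f^2=\int_U\int_X|f_m(u^{-1}x)f_m(x)|\,dx\,du\ll\int_{\sigma(u)\ll m}\sigma(u)^r\,\Xi(u)\,du\ll m^{r+r'} .$$

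*Step 4: conclusion.* By the Cauchy–Schwarz inequality and Steps 2 and 3,
$$\int_{S_m}|f\,O_\phi|=\int_{U\backslash S_m}I_f\,|O_\phi|\ll m^{-2}.$$
So $f\overline{O_\phi}$ is integrable on $X$. Now (4.5) gives the first equality in (4.3), and Fubini's theorem gives the second. ∎

*Proof of Theorem 1.* (1) Both integrability statements follow from Proposition 2. The function $O_f$ depends only on the image of $f$ in $\mathcal S(X)_{U,\psi}$. If $O_f=0$, then $Q(f,f)=0$ by (4.3). By (3.2), $e_Nf=0$ for large $N$, so the image of $f$ is zero.

(2) Let $\alpha:\mathcal S(X)\to\pi$ be a $G$-map, and let $\ell$ be a Whittaker functional on $\pi$. By $(\ast)$ there is $w\in\pi^\vee$ with $\ell=[\,\cdot\,,w]$. Averaging over $U_n$, we may assume that $w$ transforms under $J_n$ by $\psi_n^{-1}$, with $n$ large.

Define a locally constant function $\Phi$ on $X$ by $\langle\alpha f,w\rangle=\int_Xf\overline\Phi$. It transforms under $J_n$ by $\psi_n$. By Proposition 1(2), the function $\phi=1_{X_c}\Phi$ lies in $\mathcal S(X)$ for every $c$.

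Suppose that $f$ is supported in $X_c$. Then so are all its $U$-translates, and therefore
$$\ell(\alpha f)=[\alpha f,w]=Q(f,\phi)=\int_Xf\,\overline{O_\phi}.$$
Thus $\ell\circ\alpha$ is given on $X_c$ by $\overline{O_\phi}$. This function is locally integrable on $X$ and locally constant on $X^\circ$. Every compact set lies in some $X_c$. ∎

## 5. Proof of Lemma 3

Let $P\supset B$ be a proper parabolic $k$-subgroup, $\bar P\supset T$ its opposite, and $\lambda=2\rho_P$. Let $v_\lambda\in V_\lambda$ be a highest weight vector. Let $v_\lambda^\vee$ be the linear form that is $1$ on $v_\lambda$ and vanishes on the other weight spaces. The lines through $v_\lambda$ and $v_\lambda^\vee$ are stabilized by $P$ and $\bar P$ respectively.

We first choose $\mathcal C$ and $\mathcal C'$ so that, for every such $P$:

* **(i)** if $\xi\in\mathcal C$ and $\mathrm{Ad}(g^{-1})\xi\in\mathrm{Lie}(P)$, then $v^*(gv_\lambda)\ne0$;
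* **(ii)** if $\xi'\in\mathcal C'$ and $\mathrm{Ad}(g)\xi'\in\mathrm{Lie}(\bar P)$, then $v_\lambda^\vee(gv')\ne0$.

Consider (i) for $\xi=\nu$. A parabolic subalgebra containing a regular nilpotent element contains the unique Borel subalgebra through that element. So $gPg^{-1}\supset\bar B$. Then $gv_\lambda$ is a lowest weight vector, and $v^*$ does not vanish on it.

The set of $gP\in G/P$ with $v^*(gv_\lambda)=0$ is compact. So the union of the corresponding parabolic subalgebras is closed, and we have just seen that it misses $\nu$. This gives (i) for small $\mathcal C$. The proof of (ii) is the same, using that the Borel subgroup of $\nu'$ is opposite to $B'$.

Now let $(g_i)$ be a sequence in the set of the lemma, with $\xi_i=\mathrm{Ad}(g_i)\xi_i'$, $\xi_i\in\mathcal C$ and $\xi_i'\in\mathcal C'$. We show that it has a bounded subsequence.

By the Cartan decomposition, $g_i=y_ia_iy_i'$. Here $y_i,y_i'$ lie in a compact set, $a_i$ lies in the maximal split torus of $T$, and $|\beta(a_i)|\ge1$ for all positive roots $\beta$. Passing to a subsequence, we may assume that $y_i,y_i',\xi_i,\xi_i'$ converge to $y,y',\xi,\xi'$. We may also assume that, for each simple root $\beta$, the sequence $|\beta(a_i)|$ is either bounded or tends to infinity. Let $P\supset B$ be the parabolic subgroup whose Levi factor has the simple roots of the first kind.

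Suppose $P\ne G$. In the identity
$$\mathrm{Ad}(y_i^{-1})\xi_i=\mathrm{Ad}(a_i)\,\mathrm{Ad}(y_i')\xi_i',$$
both $\mathrm{Ad}(y_i^{-1})\xi_i$ and $\mathrm{Ad}(y_i')\xi_i'$ are bounded. Comparing root components gives
$$\mathrm{Ad}(y^{-1})\xi\in\mathrm{Lie}(P),\qquad \mathrm{Ad}(y')\xi'\in\mathrm{Lie}(\bar P).$$
Take $\lambda=2\rho_P$. Every other weight of $V_\lambda$ differs from $\lambda$ by a sum of simple roots, at least one of which is of the second kind. Hence $\lambda(a_i)^{-1}a_i$ converges in $\mathrm{End}(V_\lambda)$ to $v_\lambda\otimes v_\lambda^\vee$, and
$$\lambda(a_i)^{-1}\Delta_\lambda(g_i)\longrightarrow v^*(yv_\lambda)\,v_\lambda^\vee(y'v').$$
The limit is non-zero by (i) and (ii). Since $|\lambda(a_i)|\to\infty$, this contradicts $|\Delta_\lambda(g_i)|\le c$.

So $P=G$, and all roots are bounded on $(a_i)$. The $k$-rational characters of $G$ are bounded on $(a_i)$ too, by the choice of $\Lambda$. Hence $(a_i)$ is bounded. ∎

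## 6. Relative characters

In this section $G$ need not be quasi-split over $k$. Let $\mathcal D_{\rm nil}$ be the space of $K$-invariant distributions on $\mathfrak p$ supported on $\mathcal N$.

### 6.1. Wave front sets and descent

We use Heifetz's wave front set [He]. A non-zero covector $\xi$ lies outside $\mathrm{WF}_x(D)$ if there are neighbourhoods $\mathcal U$ of $x$ and $\mathcal V$ of $\xi$ with this property: for each $f\in\mathcal S(\mathcal U)$, the function $\widehat{fD}$ vanishes on $z\mathcal V$ for all $z\in k$ with $|z|$ large. Wave front sets commute with pull-back by submersions [He]. They consist of nilpotent elements in the following two cases.

* $D$ is a relative character. This is a case of the main theorem of [AGS].
* $D=\widehat E$, where the invariant polynomials are bounded on the support of the distribution $E$ on $\mathfrak p$. Indeed, up to sign $\widehat{fD}$ is supported in the sum of $\mathrm{supp}(E)$ and a compact set, and the asymptotic directions of this sum are nilpotent.

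Let $D$ be a $K$-invariant distribution on $\mathfrak p$, and let $s\in\mathfrak p$ be semisimple. The map $(y,Y)\mapsto\mathrm{Ad}(y)(s+Y)$ is a submersion on $K\times\mathcal U$, for a $K_s$-invariant neighbourhood $\mathcal U$ of $0$ in $\mathfrak p_s$. The pull-back of $D$ is $dy\otimes D_s$, with $D_s$ invariant under $K_s$.

Similarly, let $D$ be a $K$-bi-invariant distribution on $G$, and suppose that $s=g\theta(g)^{-1}$ is semisimple. We obtain $D_s$ from the map $(y,Y,y')\mapsto y\exp(Y)gy'$, where $Y\in\mathfrak p_s=(\mathfrak k+\mathrm{Ad}(g)\mathfrak k)^\perp$.

In both cases $\mathfrak p_s$ is the conormal space to the orbit. So if the wave front set of $D$ is nilpotent, then $\mathrm{WF}_0(D_s)\subset\mathcal N_s$. Also, $D$ is locally integrable near the given point if and only if $D_s$ is locally integrable near $0$.

It suffices to check local integrability at these semisimple points, because every orbit has one in its closure. On $\mathfrak p$, write $Y=s+e$ and contract $e$ by $\gamma_e\subset K_s$. On $G$, write $g\theta(g)^{-1}=s\exp(2e)$ with $e\in\mathcal N_s$. Then $g=\exp(e)g_s$ with $g_s\theta(g_s)^{-1}=s$, and we contract $e$ in the same way.

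### 6.2. Local expansions

The next proposition holds for any symmetric pair. It is a form of the expansions of Howe [Ho], Harish-Chandra [HC], and Rader and Rallis [RR], and the proof follows their method.

**Proposition 3.** *Let $D$ be a $K$-invariant distribution on an invariant neighbourhood of $0$ in $\mathfrak p$, with $\mathrm{WF}_0(D)\subset\mathcal N$. Then $D=\widehat E$ near $0$, for some $E\in\mathcal D_{\rm nil}$.*

*Proof.* Let $K_0$ be a special parahoric subgroup of $K$, in good position with respect to a maximal split torus. Choose a lattice $L\subset\mathfrak p$ stable under the corresponding Bruhat–Tits group scheme. It is $K_0$-stable and graded by the torus. Let $|\cdot|$ be the norm with unit ball $L$.

Take $e\in\mathcal N$ with $|e|=1$. By the Iwasawa decomposition, there is a cocharacter $\gamma$ that grades $L$ and defines the same filtration of $\mathfrak p$ as $\gamma_e$. Thus $e\in\mathfrak p_{\ge2}$ and $\mathfrak p_{>0}\subset[\mathfrak k,e]$. Let $b$ bound the absolute values of the weights of $\gamma$, and put
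$$a=\gamma(\varpi),\qquad M=\varpi^{-b}(L\cap\mathfrak p_{>0}),\qquad L'=L+M .$$
Then $L\subset aL'\subset\varpi^{-b}L$ and $|ae|\le q^{-2}$.

Choose $Y_v\in\mathfrak k$, linear in $v\in\mathfrak p_{>0}$, with $[Y_v,e]=v$. There is a compact open neighbourhood $V_e$ of $e$ in the unit sphere such that, for $\xi_0\in V_e$,
$$|a\xi_0|\le q^{-2},\qquad [Y_v,\xi_0]\in v+L\ \text{ for all } v\in M .$$
Let $\xi=z\xi_0$ with $|z|$ large. Then $\exp(Y_v/z)$ lies in $K_0$ and carries $\xi+L$ to $\xi+v+L$. So every $K$-invariant distribution $D$ on $\Omega=K\cdot L^\perp$ satisfies
$$\widehat D(1_{\xi+L})=[L':L]^{-1}\,\widehat D(1_{\xi+L'})=[L':L]^{-1}\,\widehat D(1_{a\xi+aL'}).\tag{6.1}$$
These terms make sense, since the Fourier transforms of the three functions are supported in $L^\perp$. The set $a\xi+aL'$ is a union of $L$-cosets whose elements have norm less than $|\xi|$.

Cover the nilpotent elements of norm $1$ by finitely many $V_e$, and let $\Gamma$ be the closed cone they generate. Let $\mathcal J$ be the space of invariant distributions $D$ on $\Omega$ such that $\widehat D(1_{\xi+L})=0$ for $\xi\notin\Gamma+L$. By (6.1) and induction on $|\xi|$, an element of $\mathcal J$ is determined by finitely many of these values. So $\mathcal J$ is finite-dimensional.

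The operator $Z$ given by $(ZD)(f)=D(f(\varpi^{-1}\cdot))$ preserves $\mathcal J$. Write $\mathcal J=\mathcal J_0\oplus\mathcal J_1$, with $Z$ nilpotent on $\mathcal J_0$ and invertible on $\mathcal J_1$. Elements of $\mathcal J_0$ vanish near $0$.

For $D\in\mathcal J_1$, rescaling $Z^{-n}D$ extends $D$ to $\varpi^{-n}\Omega$, compatibly in $n$. We obtain an invariant distribution on $\mathfrak p$ whose Fourier transform is supported in $\bigcap_n(\Gamma+\varpi^nL)=\Gamma$. This support is closed and $K$-invariant. If it contained a non-nilpotent element, the closure of the orbit of that element would contain a non-zero element of least norm. That is impossible in $\Gamma$, because $|a\xi_0|<|\xi_0|$ on $V_e$. So the support lies in $\mathcal N$, and the proposition holds for all elements of $\mathcal J$.

Finally, let $D$ be as in the statement. The part of the unit sphere outside $\Gamma$ is compact and misses $\mathcal N$. So for some $n$, the Fourier transform of $1_{\varpi^nL^\perp}D$ is supported in the union of $\Gamma$ and a compact set. After increasing $n$, it is supported in $\Gamma+\varpi^{-n}L$. Then $Z^nD\in\mathcal J$, and we conclude by rescaling. ∎

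### 6.3. Homogeneity

Assume now the hypothesis of Theorem 2, with $\mathfrak g\neq0$ semisimple. Put $d=\dim\mathfrak p$, and define $(RE)(f)=E(f(\varpi^2\cdot))$.

The space $\mathcal D_{\rm nil}$ is finite-dimensional. It has an $R$-stable filtration whose graded pieces embed in the spaces of invariant measures on the nilpotent orbits. On the orbit of $e$, the map $Y\mapsto z^2\,\mathrm{Ad}(\gamma_e(z))^{-1}Y$ fixes $e$. It acts on the tangent space $\mathfrak k/\mathfrak k_e$ with determinant $z^{t(e)}$. So the eigenvalues of $R$ on $\mathcal D_{\rm nil}$ are among the numbers $q^{t(e)}$.

We also have $R\widehat E=q^{2d}\,\widehat{R^{-1}E}$. With Lemma 2, this gives:
$$\text{the eigenvalues of }R\text{ are }\le q^{d-1}\text{ on }\mathcal D_{\rm nil},\text{ and }\ge q^{d+1}\text{ on }\widehat{\mathcal D}_{\rm nil}.\tag{6.2}$$

**Proposition 4.** *The distribution $\widehat E$ is locally integrable for every $E\in\mathcal D_{\rm nil}$.*

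The summation below is in the spirit of Tsai's proof [Ts] of Harish-Chandra's theorem. The use of (6.2) to exclude singular distributions is as in [Ai].

*Proof.* We argue by induction on $\dim\mathfrak g$. Let $s\ne0$ be semisimple. By §6.1 and Proposition 3, $(\widehat E)_s$ agrees near $0$ with the Fourier transform of an invariant distribution supported on $\mathcal N_s$. That transform is pulled back from the derived pair of $G_s$, which is smaller, so it is locally integrable. Hence $\widehat E$ is given on $\mathfrak p\smallsetminus\mathcal N$ by a locally integrable function $F_E$.

Let $P_i$ be homogeneous generators of the invariant polynomials on $\mathfrak g$. Put
$$\|Y\|=\max_i|P_i(Y)|^{1/\deg P_i},\qquad\Sigma=\{Y\in\mathfrak p:\ q^{-2}<\|Y\|\le1\}.$$
The set $\Sigma$ is open, closed and invariant, and $\mathfrak p\smallsetminus\mathcal N$ is the disjoint union of the sets $\varpi^{2n}\Sigma$.

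Let $E_i$ be a basis of $\mathcal D_{\rm nil}$. The measure $\mu=1_\Sigma\sum_i|F_{E_i}|\,dY$ is invariant and locally finite, and the invariant polynomials are bounded on its support. By Proposition 3, $\widehat\mu=\widehat{E'}$ near $0$ for some $E'\in\mathcal D_{\rm nil}$. So for any lattice $L$ and large $n$, (6.2) gives
$$\mu(\varpi^{-2n}L)=(R^nE')(1_L)\ll n^A q^{n(d-1)},$$
with $A=\dim\mathcal D_{\rm nil}$. By the other half of (6.2),
$$|R^{-n}F_E|\ll n^Aq^{-n(d+1)}\sum_i|F_{E_i}| .$$
Therefore
$$\int_{L\cap\varpi^{2n}\Sigma}|F_E|=\int_{\varpi^{-2n}L\cap\Sigma}|R^{-n}F_E|\ll n^{2A}q^{-2n}.$$
This is summable, and $L$ misses $\varpi^{2n}\Sigma$ for $n$ very negative. So $F_E$ is locally integrable on all of $\mathfrak p$.

The map $\widehat E\mapsto\widehat E-F_E$ now goes from $\widehat{\mathcal D}_{\rm nil}$ to $\mathcal D_{\rm nil}$ and commutes with $R$. By (6.2) it is zero. ∎

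### 6.4. Proof of Theorem 2

(1) Both kinds of distribution have nilpotent wave front sets. By §6.1 and Proposition 3, each descent is, near $0$, the Fourier transform of an invariant distribution supported on $\mathcal N_s$. Proposition 4, applied to the derived pair of $G_s$, shows that it is locally integrable.

(2) Call a test function *null* if its regular semisimple orbital integrals vanish. The fibres of the map to the invariant quotient are finite disjoint unions of closed sets $Z_s$, where $Z_s$ consists of the points whose semisimple part is $K$-conjugate to $s$. By Bernstein's localization principle [Be1], a function is killed by all invariant distributions once it is killed by those supported on the sets $Z_s$.

Harish-Chandra's descent (see [HC], [AG]) attaches to a null function $f$ a null function $f_s$ on $\mathfrak p_s$. The value at $f$ of an invariant distribution supported on $Z_s$ is the value at $f_s$ of an invariant distribution supported on $\mathcal N_s$. Here we restrict $f_s$ to the derived algebra, and pass to subgroups of finite index by averaging.

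It therefore suffices to show that $\mathcal D_{\rm nil}$ kills the null functions on $\mathfrak p$, when $\mathfrak g$ is semisimple. We argue by induction on $\dim\mathfrak g$. Let $\mathcal E$ be the space of null functions modulo those killed by all invariant distributions. By the induction hypothesis and the reduction above, $\mathcal E$ injects into the dual of $\mathcal D_{\rm nil}$. So, by (6.2), the eigenvalues of $f\mapsto f(\varpi^2\cdot)$ on $\mathcal E$ are at most $q^{d-1}$.

The Fourier transform preserves null functions. Indeed, let $\mu_\xi$ be a regular semisimple orbital integral. By part (1), $\widehat\mu_\xi$ is an invariant locally integrable function. By the Weyl integration formula, $\mu_\xi(\widehat f)=\int\widehat\mu_\xi f$ then vanishes for null $f$.

So the Fourier transform is an automorphism of $\mathcal E$. It follows that the same eigenvalues are also at least $q^{d+1}$. Hence $\mathcal E=0$. ∎

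## 7. Examples

In these examples Theorem 1 applies to the forms for which $G$ is quasi-split over $k$, and Theorem 2 applies to all forms.

1. For the group case, Theorem 1 is Corollary 1, and Theorem 2 recovers Harish-Chandra's theorems.

2. For Galois pairs, Theorem 2(1) recovers [Ha]. Theorem 1 includes the relative Bessel distributions of the Jacquet–Ye trace formula, on spaces of Hermitian matrices.

3. Both theorems apply to all split symmetric spaces. These include $\mathrm{GL}_n/\mathrm{SO}_n$, $\mathrm{Sp}_{2n}/\mathrm{GL}_n$, $\mathrm{SO}_{2n+1}/\mathrm{SO}_n\times\mathrm{SO}_{n+1}$, and the exceptional pairs of types $G_2/A_1A_1$, $F_4/C_3A_1$, $E_6/C_4$, $E_7/A_7$ and $E_8/D_8$.

4. Both apply to $\mathrm{GL}_{2n}/\mathrm{GL}_n\times\mathrm{GL}_n$ and its unitary forms, to $\mathrm{SO}_{2n+2}/\mathrm{SO}_n\times\mathrm{SO}_{n+2}$, and to $E_6/A_5A_1$.

5. For $\mathrm{GL}_{2n+1}/\mathrm{GL}_n\times\mathrm{GL}_{n+1}$, only Theorem 1 applies. When $n=1$ we have $\mathfrak p=V\oplus V^*$ with $\dim V=2$. The natural measure on the cone $v^*(v)=0$ lies in $\mathcal D_{\rm nil}$ and is its own Fourier transform. So the Lie algebra statement in Theorem 2(1) is false for this pair.

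## 8. Concluding remarks

Theorem 1 expresses the generic part of the Plancherel formula of $X$ in terms of functions. Following [Be2], write
$$\|f\|^2=\int\sum_i\|\alpha_{\pi,i}f\|^2\,d\mu(\pi),$$
with $G$-maps $\alpha_{\pi,i}:\mathcal S(X)\to\pi$ to irreducible unitary representations. On such a $\pi$, the Hermitian form given by the stable integral is $|\ell_\pi|^2$ for a Whittaker functional $\ell_\pi$, which is zero if $\pi$ is not $\psi$-generic. Let $j_{\pi,i}$ be the locally integrable function representing $\ell_\pi\circ\alpha_{\pi,i}$.

**Corollary 2.** *Under the hypotheses of Theorem 1, for every $f\in\mathcal S(X)$,*
$$\int_{U\backslash X^\circ}|O_f|^2=\int\sum_i\Big|\int_Xf\,j_{\pi,i}\Big|^2d\mu(\pi).$$
*In particular, for every $\psi$, the $\psi$-generic representations have positive measure in $L^2(X)$.*

*Proof.* By Proposition 1(1), the index $N$ in (3.2) can be chosen independently of $\pi$. Apply the Plancherel formula to $e_Nf$ and use (4.3). ∎

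The last assertion is a converse to Prasad's theorem which assumes that the pair is quasi-split only over $\bar k$.

We have not determined the measure $\mu$, and we do not address the question in [Pr] about generic members of $L$-packets. The proofs use the exponential map, so fields of positive characteristic are not covered.
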